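\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\R^n}
\newcommand{\Sn}{\mathbb{S}^{n-1}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Leb}{\mathcal{L}}
\newcommand{\Hau}{\mathcal{H}}
\newcommand{\Cur}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mres}{\mathbin{\vrule height 1.6ex depth 0pt width
0.13ex\vrule height 0.13ex depth 0pt width 1.3ex}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\spt}{spt}
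\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}

\title{Lines of principal action in space:\\
A sharp \(\pi/4\) law for optimal Michell structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Michell's problem of carrying a given load with a framework of least volume.
Its solutions are matrix-valued measures, and they are traditionally pictured as families of
curved bars, the lines of principal action. Whether the least volume is always attained by such a
family is a question left open by Bouchitt\'e, Gangbo, and Seppecher.

We show that the answer is negative in every dimension \(n\ge3\), and in dimension three we find the
exact extent of the failure. For each load in \(\R^3\) composed of point forces and a body force of
bounded variation, some optimal structure has at least the fraction \(\pi/4\) of its volume in
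lines of principal action. For each \(\eps>0\) there is a smooth, compactly supported load whose
optimal structure is unique and has at most the fraction \(\pi/4+\eps\) of its volume in rectifiable
curves of any kind.

The lower bound rests on a regularity theorem, valid for all minimizers in all dimensions:
the tensile and the compressive parts of an optimal stress separately have measure divergence.
Where the extreme principal strains are uniformly simple, the structure consists entirely of curves,
and their curvature is square integrable.
\end{abstract}

\noindent\textbf{Keywords:} Michell trusses, lines of principal action, Smirnov decomposition,
monotone maps, convex duality.

\noindent\textbf{MSC2020 classification:} 74P05, 49Q20, 49N60, 49J45.

\section{Introduction}\label{sec:intro}

Let \(F\) be a \emph{load} in \(\Rn\), \(n\geq 2\). By this we mean a finite, compactly supported
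\(\Rn\)-valued measure whose work \(\ell(w)=\int w\cdot\mathrm{d}F\) vanishes on all infinitesimal
rigid motions \(w\). Let \(\Sym_n\) be the space of symmetric \(n\times n\) matrices, and let \(|S|_1\)
be the sum of the absolute values of the eigenvalues of \(S\in\Sym_n\).
Michell's problem~\cite{michell} of finding the lightest framework that carries \(F\) reads
\begin{equation}\label{eq:michell}
  p^*(F)=\min\{\,|\sigma|_1(\Rn) \mid \sigma\in\mathcal{M}(\Rn;\Sym_n),\ -\Div\sigma=F\,\}.
\end{equation}
Here the \emph{stress} \(\sigma\) is a finite matrix-valued Radon measure, and its total variation
\(|\sigma|_1\) with respect to the norm \(|\cdot|_1\) describes the distribution of the material.
In the plane, \eqref{eq:michell} is also the vanishing material limit of compliance minimization for
elastic solids~\cite{allairekohn,olbermann,bir}. In space the limit for solids involves a different
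norm~\cite{bir,air}, while~\eqref{eq:michell} remains the model for structures assembled from bars.

The scalar counterpart of~\eqref{eq:michell} is a mass transport problem, and its solutions are
superpositions of transport rays~\cite{bb}. Evgrafov and Bellido~\cite{eb} introduced a nonlocal
approach to this scalar problem, see also~\cite{evgrafov}, and named the computation of lines of
principal action in optimal elastic structures as the goal behind it. Such a goal presupposes that
the lines exist. They do in the classical explicit solutions, but a general minimizer
of~\eqref{eq:michell} is merely a measure.

The existence question was made precise by Bouchitt\'e, Gangbo, and Seppecher~\cite{bgs}.
A curve \(c\) with unit tangent \(t\), under unit tension, carries the stress
\(\sigma^c=t\otimes t\,\Hau^1\mres c\). A measure \(\gamma\geq0\) on curves thus has the stress
\(\sigma[\gamma]=\int\sigma^c\dd\gamma\) and the volume \(V(\gamma)=\int\len(c)\dd\gamma\).
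With one family of curves in tension and one in compression we obtain the problem
\begin{equation}\label{eq:curves}
  \inf\{\,V(\gamma_+)+V(\gamma_-)\mid -\Div(\sigma[\gamma_+]-\sigma[\gamma_-])=F\,\}.
\end{equation}
It is shown in~\cite{bgs} that this infimum equals \(p^*(F)\), and optimality conditions are derived
there, but attainment is left open; see also~\cite{gangbo}. Later work has produced necessary
conditions for optimal frames of finitely or countably many bars~\cite{fhir,granowski}.
Bo{\l}botowski and Bouchitt\'e~\cite{hessian} have proved a decomposition into bars for the related
grillage problem, and they point out that their transport approach has no known counterpart
for~\eqref{eq:michell}.

Our aim is to settle the attainment question for \(n\geq3\), and to determine how much of an optimal
structure is made of curves. Let \(\Lambda(\sigma)\) be the supremum of the volumes of families of curves
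which fit inside a stress \(\sigma\), see Definition~\ref{def:share}. We call a load \emph{regular} if
outside of a finite set it is a function of locally bounded variation. This class contains
point forces, piecewise smooth body forces, and their sums. Our main result is that in \(\R^3\)
\begin{equation}\label{eq:main}
  \inf_{F\neq0\text{ regular}}\ \sup_{\sigma\text{ optimal for }F}\
  \frac{\Lambda(\sigma)}{p^*(F)}=\frac{\pi}{4}.
\end{equation}
The infimum is approached by loads \(F\in C^\infty_c(\R^3;\R^3)\) whose optimal stress is unique and
bounded. In particular, \eqref{eq:curves} may have no solution even for smooth data, and the same is true for
every \(n\ge3\). In high dimensions the left hand side of~\eqref{eq:main} is of the order \(n^{-1/2}\).

We admit all rectifiable curves, whereas~\cite{bgs} works with curves of bounded curvature.
The non-existence result is therefore independent of any smoothness requirement on the bars.
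For the existence results, curvature is a separate issue. We will show that where the extreme
principal strains are uniformly simple, every minimizer consists entirely of curves, and that these satisfy an
\(L^2\) curvature bound.

The paper is organized as shown in Figure~\ref{roadmap}. Section~\ref{sec:statement} contains the
definitions and the known duality theory. In Section~\ref{sec:regularity} we show that the optimal
strain, averaged over a horizon \(\delta\), violates the optimality conditions only by \(O(\delta^2)\).
This allows us to separate tension from compression (Theorem~\ref{thm:div}), to extract curves from
each of them (Theorem~\ref{thm:lines}), and to bound the curvature (Theorem~\ref{thm:curvature}).
The extracted share depends on the rank: it is at least \(1\), \(\pi/4\), and \(2/3\) for ranks one, two, and three.
In Section~\ref{sec:definite} we prove that for any load the tensile and the compressive parts of a
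generic minimizer never have full rank (Theorem~\ref{thm:rank}), which removes the value \(2/3\) in
\(\R^3\). Section~\ref{sec:cost} constructs the extremal loads (Theorem~\ref{thm:example}) and concludes
with~\eqref{eq:main} (Theorem~\ref{thm:main}). The sources of the tools we borrow are indicated where
the tools are used.

\begin{figure}[htb]
\centering
\begin{tikzpicture}[every node/.style={draw,align=center,font=\small,
  minimum width=2.9cm,minimum height=1cm}]
\node (a1) at (0,2.8) {Proposition~\ref{prop:second}\\ strain estimate};
\node (a2) at (3.7,2.8) {Theorem~\ref{thm:div}\\ \(\Div\sigma_\pm\) are measures};
\node (a3) at (7.5,2.8) {Theorem~\ref{thm:lines}\\ extraction of curves};
\node (b1) at (0,1.4) {Proposition~\ref{prop:cutoff}\\ monotone fields};
\node (b2) at (3.7,1.4) {Proposition~\ref{prop:replace}\\ local replacement};
\node (b3) at (7.5,1.4) {Theorem~\ref{thm:rank}\\ rank at most \(n-1\)};
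\node (c1) at (0,0) {Proposition~\ref{prop:flat}\\ dense cuts};
\node (c2) at (3.7,0) {Proposition~\ref{prop:rigid}\\ curved sheets};
\node (c3) at (7.5,0) {Theorem~\ref{thm:example}\\ extremal loads};
\node[fill=lightgray] (m) at (11.3,1.4) {Theorem~\ref{thm:main}\\ the share \(\pi/4\)};
\draw[->,thick] (a1)--(a2); \draw[->,thick] (a2)--(a3); \draw[->,thick] (a3.east)--(m);
\draw[->,thick] (b1)--(b2); \draw[->,thick] (b2)--(b3); \draw[->,thick] (b3)--(m);
\draw[->,thick] (c1)--(c2); \draw[->,thick] (c2)--(c3); \draw[->,thick] (c3.east)--(m);
\end{tikzpicture}
\caption{Dependence of the results. The first two rows give the lower bound
in~\eqref{eq:main}, and the third row gives the upper bound.}\label{roadmap}
\end{figure}

\section{Statement of the problems}\label{sec:statement}

\subsection{Optimal stresses and displacements}

We write \(B_r\) for the open ball of radius \(r\) about the origin, \(e(w)\) for the symmetric part of
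\(\nabla w\), and \(A:B=\tr(A^TB)\). The symbol \(|\cdot|\) stands for the Euclidean norm of a vector or a
matrix, the total variation of a vector measure, or the measure of a set. Inequalities between symmetric
matrices, and between \(\Sym_n\)-valued measures, refer to quadratic forms. Given a stress \(\sigma\) we put
\[
  \mu=|\sigma|_1,\qquad \sigma=S\mu,\qquad \sigma_\pm=S_\pm\mu,
\]
where \(S_\pm\geq0\) are the positive and the negative parts of the matrix \(S=S_+-S_-\). Thus
\(\tr S_++\tr S_-=1\), \(\mu\)-a.e. We call \(\sigma_+\) the tensile and \(\sigma_-\) the compressive part of
\(\sigma\). The constraint in~\eqref{eq:michell} means that
\begin{equation}\label{eq:equil}
  \int e(w):\mathrm{d}\sigma=\ell(w),\qquad\forall w\in C^1_c(\Rn;\Rn).
\end{equation}
The set of solutions to~\eqref{eq:michell} is denoted by \(\Sigma(F)\). The dual problem is
\begin{equation}\label{eq:dual}
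  \max\{\,\ell(u)\mid u\in C(\Rn;\Rn),\ -I\le e(u)\le I\text{ in the sense of distributions}\,\}.
\end{equation}
We will use Korn's inequalities on a ball \(B\), see~\cite{temam}: for each \(w\) there are rigid motions
\(R\), \(R'\) with \(\|w-R\|_{W^{1,q}(B)}\le C\|e(w)\|_{L^q(B)}\), \(1<q<\infty\), and
\(\|w-R'\|_{L^1(B)}\le C\|e(w)\|_{L^1(B)}\). In particular, the fields feasible in~\eqref{eq:dual} belong to
\(W^{1,q}_{\rm loc}\) for all \(q<\infty\). The next statement is known~\cite{bb,bgs}; we recall the short proof.

\begin{proposition}\label{prop:duality}
Both~\eqref{eq:michell} and~\eqref{eq:dual} admit solutions, and their optimal values agree.
For every feasible stress, \eqref{eq:equil} holds for all \(w\in C^1(\Rn;\Rn)\) with bounded \(e(w)\).
\end{proposition}
\begin{proof}
By the inequalities of Korn and Morrey, for each \(r>0\) there is a rigid motion \(R_r\) with
\(|w-R_r|\le Cr\|e(w)\|_{L^\infty}\) on \(B_{2r}\). Let \(\chi\in C_c^\infty(B_2)\) equal one on \(B_1\).
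The fields \(\chi(\cdot/r)(w-R_r)\) have uniformly bounded strains, equal to \(e(w)\) on \(B_r\), and for large
\(r\) their work is \(\ell(w)\). Dominated convergence gives the last claim. Applying it to mollifications
of a field \(u\) feasible in~\eqref{eq:dual}, we get \(\ell(u)\le|\sigma|_1(\Rn)\) for each feasible \(\sigma\).

The same estimate shows that \(e(w)\mapsto\ell(w)\), \(w\in C^1_c\), is a bounded functional on a subspace of
\(C_0(\Rn;\Sym_n)\), where \(\Sym_n\) carries the operator norm. The feasible stresses are exactly its bounded
extensions. By the Hahn--Banach theorem the minimum in~\eqref{eq:michell} is attained and equals
\(\sup\{\,\ell(w)\mid w\in C^1_c,\ -I\le e(w)\le I\,\}\). Modulo rigid motions, a maximizing sequence is
bounded in \(W^{1,q}_{\rm loc}\), \(q>n\), and its locally uniform limit points solve~\eqref{eq:dual}.
\end{proof}

\begin{proposition}\label{prop:set}
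Let \(F\) be a load.
\begin{enumerate}
\item If stresses \(\tau_\pm\ge0\) satisfy \(-\Div(\tau_+-\tau_-)=F\) and
\(\tr(\tau_++\tau_-)(\Rn)\le p^*(F)\), then \(\sigma=\tau_+-\tau_-\in\Sigma(F)\) and \(\sigma_\pm=\tau_\pm\).
\item The set \(\Sigma(F)\) is compact and metrizable in the weak\(^*\) topology. For each bounded continuous
\(\Xi:\Rn\to\Sym_n\), the maps \(\sigma\mapsto\int\Xi:\mathrm{d}\sigma_\pm\) are continuous on it.
\end{enumerate}
\end{proposition}
\begin{proof}
\begin{enumerate}
\item For matrices \(T_\pm\geq0\) and \(E=\operatorname{sign}(T_+-T_-)\) we have
\[\tr(T_++T_-)-|T_+-T_-|_1=(I-E):T_++(I+E):T_-\geq0.\]
Equality forces \(ET_\pm=\pm T_\pm\), so that \(T_+\) and \(T_-\) have orthogonal ranges. We apply this to the
densities of \(\tau_\pm\). As \(p^*(F)\le|\sigma|_1(\Rn)\), equality holds almost everywhere.
\item Let \(\sigma_j\in\Sigma(F)\). Along a subsequence, \((\sigma_j)_\pm\) converge weakly\(^*\) to some
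\(\tau_\pm\), to which point~1 applies. Hence the limit of \(\sigma_j\) is optimal and has the parts
\(\tau_\pm\). Their total trace is \(p^*(F)\), so no mass escapes to infinity, and the convergence extends to
bounded continuous test functions. Metrizability follows from boundedness.\qedhere
\end{enumerate}
\end{proof}

\subsection{Superpositions of curves}

Let \(\Cur\) be the set of non-constant Lipschitz maps \(c:[0,1]\to\Rn\), viewed as a Borel subset of
\(C([0,1];\Rn)\). We write \(t=c'/|c'|\) for the unit tangent and \(\int_c\cdot\dd s\) for integration with respect to
the arc length, counting multiplicity. A \emph{family of curves} is a Borel measure \(\gamma\geq0\) on \(\Cur\), not
necessarily finite, such that \(V(\gamma)=\int\len(c)\dd\gamma<\infty\). Its stress is given by
\[
  \int\Xi:\mathrm{d}\sigma[\gamma]=\int_{\Cur}\int_c t\cdot\Xi t\dd s\dd\gamma(c),
\]
for bounded Borel \(\Xi:\Rn\to\Sym_n\). Note that \(V(\gamma)=\tr\sigma[\gamma](\Rn)\).

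\begin{definition}\label{def:share}
The \emph{volume in curves} of a stress \(\sigma\) is
\[
  \Lambda(\sigma)=\sup\{\,V(\gamma_+)+V(\gamma_-)\mid
  \sigma[\gamma_+]\le\sigma_+,\ \sigma[\gamma_-]\le\sigma_-\,\}.
\]
We denote the left hand side of~\eqref{eq:main}, for loads in \(\Rn\), by \(\Theta_n\).
\end{definition}

\begin{remark}\label{rem:attain}
If \((\gamma_+,\gamma_-)\) is feasible in~\eqref{eq:curves} and has the volume \(p^*(F)\), then by
Proposition~\ref{prop:set} the stress \(\sigma=\sigma[\gamma_+]-\sigma[\gamma_-]\) is optimal and
\(\Lambda(\sigma)=p^*(F)\). Thus~\eqref{eq:curves} has no solution when \(\Lambda<p^*(F)\) on \(\Sigma(F)\).
\end{remark}

The constants which govern \(\Lambda\) are
\begin{equation}\label{eq:theta}
  K_k=\frac{1}{|\mathbb{S}^{k-1}|}\int_{\mathbb{S}^{k-1}}|b_1|\dd b,\qquad
  \vartheta_k=\frac{1}{kK_k}=\frac{\sqrt{\pi}\,\Gamma(\frac{k+1}{2})}{k\,\Gamma(\frac k2)}.
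\end{equation}
We have \(\vartheta_1=1\), \(\vartheta_2=\pi/4\), \(\vartheta_3=2/3\), and
\(\vartheta_k\sim\sqrt{\pi/(2k)}\) as \(k\to\infty\).

\section{Analysis of optimal stresses}\label{sec:regularity}

In this section we fix a load \(F\), a stress \(\sigma\in\Sigma(F)\), and a solution \(u\) to~\eqref{eq:dual},
and we abbreviate \(e=e(u)\). We also fix an open set \(U\) in which \(F\) is a function of locally bounded
variation. Nothing is assumed about \(F\) outside of \(U\); for example, \(U=\Rn\setminus\spt F\) is always allowed.

\subsection{A second order estimate for the averaged strain}

We average over a horizon \(\delta\in(0,1)\) with a particular singular kernel. For \(|x|<1\) let
\[
  \rho(x)=\frac{|x|^{1-n}}{|\Sn|},\qquad N(x)=\frac{1}{|\Sn|}\int_{|x|}^1(1-r)r^{1-n}\dd r,
\]
and extend both functions by zero. Put \(\rho_\delta=\delta^{-n}\rho(\cdot/\delta)\) and
\(N_\delta=\delta^{2-n}N(\cdot/\delta)\). Then \(\rho_\delta\) is a probability density, and
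\(\Delta N_\delta\) equals \(\rho_\delta\) minus the Dirac mass at the origin. The reason for our choice of
\(\rho\) is the first of the inequalities
\begin{equation}\label{eq:kernel}
  |\nabla N_\delta|\le\delta\rho_\delta,\qquad \|N_\delta\|_{L^1}\le C\delta^2 .
\end{equation}
Since \(\rho\in L^{q}\) for \(q<n/(n-1)\), the field \(u_\delta=\rho_\delta*u\) is of class \(C^1\). Its strain is
\(e_\delta=\rho_\delta*e\). We measure the violation of the optimality conditions by
\[
  d_\delta=1-e_\delta:S=(I-e_\delta):S_++(I+e_\delta):S_-,
\]
where both terms on the right are non-negative. Proposition~\ref{prop:duality} gives
\begin{equation}\label{eq:gap}
  \int d_\delta\dd\mu=\ell(u-u_\delta)\to0,\qquad\text{as }\delta\searrow0.
\end{equation}
In particular, if \(\sigma[\gamma_\pm]\le\sigma_\pm\), then
\(\int\!\int_c(1\mp t\cdot e_\delta t)\dd s\dd\gamma_\pm\to0\). In this sense all the curves counted by
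\(\Lambda(\sigma)\) follow the principal strains \(\pm1\), that is, they are lines of principal action.

The quantity \(d_\delta\) also controls other averages of \(e\). Let \(|g|\le\rho_\delta\), and let \(t\) be a unit
vector. As \(0\le I\mp e\le2I\), Jensen's inequality yields, at every point,
\begin{equation}\label{eq:cs}
  |(g*(I\mp e))t|^2\le\rho_\delta*|(I\mp e)t|^2\le2\,t\cdot(I\mp e_\delta)t.
\end{equation}
Let us apply this to the eigenvectors of \(S\), with the sign given by the eigenvalue, and sum with the
absolute values of the eigenvalues as weights. If \(\int g=0\), then \(g*I=0\), and we get
\begin{equation}\label{eq:cs2}
  |(g*e)S|^2\le2d_\delta,\qquad\mu\text{-a.e.}
\end{equation}

The following estimate is in the spirit of the \(H^1_{\rm loc}\) regularity of stresses in perfect
plasticity~\cite{bf}, with the roles of stress and strain exchanged.

\begin{proposition}\label{prop:second}
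For each \(\phi\in C^\infty_c(U)\) there is \(C>0\) such that \(\int\phi^2d_\delta\dd\mu\le C\delta^2\) for all
\(\delta\in(0,1)\).
\end{proposition}
\begin{proof}
Let \(\psi=\phi^2\). Testing~\eqref{eq:equil} with \(\psi u_\delta\) gives
\[\int\psi(1-d_\delta)\dd\mu+\int u_\delta\cdot S\nabla\psi\dd\mu=\ell(\psi u_\delta).\]
We subtract this identity from its limit as \(\delta\searrow0\), which is known from~\eqref{eq:gap}:
\begin{equation}\label{eq:local}
  \int\psi d_\delta\dd\mu=\int(u_\delta-u)\cdot S\nabla\psi\dd\mu-\ell(\psi(u_\delta-u)).
\end{equation}
The matrix field \(M=N_\delta*e\) is of class \(C^1\), and \(|M|\le C\delta^2\). From the identity
\(\Delta u=2\Div e-\nabla\tr e\) we obtain
\[
  u_\delta-u=N_\delta*\Delta u=2\Div M-\nabla\tr M.
\]
We insert this into~\eqref{eq:local} and estimate the resulting terms. Since \(\psi F\in BV(\Rn;\Rn)\),
integration by parts shows that \(|\ell(\psi(u_\delta-u))|\le C\delta^2\).
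Testing~\eqref{eq:equil} with \((\tr M)\nabla\psi\), we find that
\[
  \bigg|\int\nabla\tr M\cdot S\nabla\psi\dd\mu\bigg|
  =\bigg|\ell((\tr M)\nabla\psi)-\int(\tr M)\nabla^2\psi:\mathrm{d}\sigma\bigg|\le C\delta^2.
\]
Finally, by~\eqref{eq:kernel} we may use~\eqref{eq:cs2} with \(g=\delta^{-1}\partial_jN_\delta\). Hence
\(|S\,\partial_jM|=|(\partial_jM)S|\le\delta\sqrt{2d_\delta}\), and
\[
  \bigg|\int\Div M\cdot S\nabla\psi\dd\mu\bigg|\le C\delta\int|\phi||\nabla\phi|\sqrt{d_\delta}\dd\mu
  \le C\delta\bigg(\int\phi^2d_\delta\dd\mu\bigg)^{1/2}.
\]
The finite number \(Y=\int\phi^2d_\delta\dd\mu\) thus satisfies \(Y\le C\delta^2+C\delta Y^{1/2}\), and the claim follows.
\end{proof}

In the rest of the section we also need a smooth probability density \(\eta\in C_c^\infty(B_1)\). We put
\(\tilde e_\delta=\delta^{-n}\eta(\cdot/\delta)*e\). As \(\eta+|\nabla\eta|\le C\rho\), the
inequalities~\eqref{eq:cs} and~\eqref{eq:cs2} apply, up to a constant, to the kernels of
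\(\tilde e_\delta\) and of \(\delta\,\partial_j\tilde e_\delta\), respectively.

\begin{theorem}\label{thm:div}
There is a vector field \(\kappa\in L^2_{\rm loc}(U,\mu;\Rn)\) such that
\[-\Div(\sigma_++\sigma_-)=eF+\kappa\mu\qquad\text{in }U.\]
In particular, \(\Div\sigma_+\) and \(\Div\sigma_-\) are Radon measures in \(U\).
\end{theorem}
\begin{proof}
For \(\varphi\in C_c^\infty(U;\Rn)\) we test~\eqref{eq:equil} with \(\tilde e_\delta\varphi\):
\[
  \int\nabla\varphi:(\tilde e_\delta S)\dd\mu=\ell(\tilde e_\delta\varphi)+\int\varphi\cdot\kappa_\delta\dd\mu,
  \qquad(\kappa_\delta)_i=-\sum_j[(\partial_j\tilde e_\delta)S]_{ij}.
\]
By~\eqref{eq:cs} and~\eqref{eq:cs2} we have \(|\tilde e_\delta S-(S_++S_-)|^2\le Cd_\delta\) and
\(|\kappa_\delta|^2\le C\delta^{-2}d_\delta\). Proposition~\ref{prop:second} now shows that
\(\tilde e_\delta S\to S_++S_-\), and that \(\kappa_\delta\) is bounded, in \(L^2_{\rm loc}(U,\mu)\).
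Moreover, \(\ell(\tilde e_\delta\varphi)\to\ell(e\varphi)\), because \(F\) is absolutely continuous in \(U\).
Any weak limit point \(\kappa\) of \(\kappa_\delta\) has the required property. The last claim follows since
\(-\Div(\sigma_+-\sigma_-)=F\).
\end{proof}

\subsection{Existence of lines of principal action}

We will use Smirnov's decomposition theorem~\cite[Theorem~C]{smirnov} in the following form. Let \(X\) be a
finite \(\Rn\)-valued measure whose divergence is a finite measure. Then \(X=X_0+X_1\), where \(\Div X_0=0\),
\(|X|=|X_0|+|X_1|\), and
\begin{equation}\label{eq:smirnov}
  X_1=\int t\,\Hau^1\mres c\dd\gamma(c),\qquad|X_1|=\int\Hau^1\mres c\dd\gamma(c),
\end{equation}
for a measure \(\gamma\) on injective curves with \(2\gamma(\Cur)=|\Div X|(\Rn)\).

The plan is to decompose the vector measures \(\sigma_\pm b\), and then to average over the unit vectors \(b\), as in
the Cauchy--Crofton formula. For a matrix \(T\geq0\) this leads to
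\[
  \Phi(T)=\frac{1}{K_n|\Sn|}\int_{\Sn}\frac{Tb\otimes Tb}{|Tb|}\dd b,
\]
where the integrand is zero if \(Tb=0\).

\begin{proposition}\label{prop:phi}
We have \(0\le\Phi(T)\le T\). If \(\rank T\le k\), then \(\tr\Phi(T)\geq\vartheta_k\tr T\).
In particular, \(\Phi(T)=T\) when \(\rank T\le1\).
\end{proposition}
\begin{proof}
We may assume that \(T\) is diagonal, with the entries \(\lambda_1,\dots,\lambda_k,0,\dots,0\). By reflection
symmetry \(\Phi(T)\) is diagonal too. The first claim follows from
\(\lambda_i^2b_i^2/|Tb|\le\lambda_i|b_i|\). Next, \(\tr\Phi(T)\) is \(K_n^{-1}\) times the mean of \(|Tb|\).
This is a convex and symmetric function of \((\lambda_1,\dots,\lambda_k)\), so for a given trace it is smallest
at \(T=k^{-1}(\tr T)\Pi\), where \(\Pi\) is the projection onto \(\R^k\). As \(K_k|\Pi b|\) is the mean of
\(|a\cdot b|\) over \(a\in\mathbb{S}^{k-1}\), the mean of \(|\Pi b|\) over \(\Sn\) is \(K_n/K_k\).
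This proves the second claim, and the third one follows from \(\vartheta_1=1\).
\end{proof}

\begin{theorem}\label{thm:lines}
There are families \(\gamma_\pm\) of injective curves in \(U\), which give finite mass to the curves meeting any given
compact subset of \(U\), such that
\[\sigma[\gamma_\pm]=\Phi(S_\pm)\,\mu\mres U\le\sigma_\pm.\]
On the part of \(U\) where \(\rank S_\pm\le k\) we have \(\tr\sigma[\gamma_\pm]\geq\vartheta_k\tr\sigma_\pm\),
and on the part where \(\rank S_\pm\le1\) we have \(\sigma[\gamma_\pm]=\sigma_\pm\).
\end{theorem}
\begin{proof}
Let \(T\) be \(S_+\) or \(S_-\), let \(0\le\chi\in C_c^\infty(U)\), and let \(b\in\Sn\). By Theorem~\ref{thm:div},
the divergence of \(X=\chi Tb\,\mu\) is a finite measure, with mass bounded uniformly in \(b\). In Smirnov's
decomposition, the equality \(|X|=|X_0|+|X_1|\) implies that \(X_0=gX\) with \(0\le g\le1\). Testing
\(\Div X_0=0\) with \(x\mapsto b\cdot x\) gives \(\int g\chi\,b\cdot Tb\dd\mu=0\). Since \(T\geq0\), it follows that
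\(X_0=0\). The two identities in~\eqref{eq:smirnov} then force \(t=Tb/|Tb|\) almost everywhere on almost every
curve. We have found measures \(\gamma_b\) of uniformly bounded mass, carried by injective curves in
\(\spt\chi\), such that
\[
  \sigma[\gamma_b]=\chi\,\frac{Tb\otimes Tb}{|Tb|}\,\mu.
\]
The last identity can be checked on countably many continuous test functions, so the pairs \((b,\gamma_b)\)
with all these properties form a Borel set. By the Jankov--von Neumann selection
theorem~\cite[Theorem~18.1]{kechris} we may take \(b\mapsto\gamma_b\) measurable. The finite measure
\((K_n|\Sn|)^{-1}\int\gamma_b\dd b\) then has the stress \(\chi\Phi(T)\mu\). It remains to sum over a locally
finite partition of unity in \(U\), and to use Proposition~\ref{prop:phi}.
\end{proof}

\subsection{Curvature of the lines}

On a smooth curve parametrized by the arc length, \(|(t\otimes t)'|^2\) is twice the squared curvature.
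The next result therefore confirms the classical picture of a Michell structure wherever the principal
directions are well defined.

\begin{theorem}\label{thm:curvature}
Assume that the second largest eigenvalue of \(e\) is at most \(1-\lambda\), for some \(\lambda>0\), almost
everywhere in an open set \(U'\subset U\). Then the family \(\gamma_+\) of Theorem~\ref{thm:lines} satisfies
\(\sigma[\gamma_+]=\sigma_+\) in \(U'\). For each open \(W\Subset U'\) and \(\gamma_+\)-almost every curve, \(t\otimes t\)
is a \(W^{1,2}\) function of the arc length on the part of the curve inside \(W\), and
\[
  \int_{\Cur}\int_c\mathbf{1}_W|(t\otimes t)'|^2\dd s\dd\gamma_+<\infty.
\]
The same holds for \(\gamma_-\) and \(\sigma_-\), with \(-e\) in place of \(e\).
\end{theorem}
\begin{proof}
Let \(E=I-\tilde e_\delta\) have the eigenvalues \(0\le\lambda_1\le\lambda_2\le\dots\) The sum of the two smallest
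eigenvalues is a concave function of a matrix. Hence \(\lambda_1+\lambda_2\geq\lambda\) in \(W\) for small
\(\delta\), and
\[\tfrac{\lambda}{2}(\tr S_+-\lambda_{\max}(S_+))\le E:S_+\le Cd_\delta.\]
In view of~\eqref{eq:gap}, \(\rank S_+\le1\) in \(U'\), which gives the first claim.

Let \(f\) be a smooth function equal to one on \((-\infty,\lambda/8]\) and to zero on \([\lambda/4,\infty)\), and put
\(\Pi_\delta=f(E)\). For \(x\in W\) and a unit vector \(t\), let \(a=t\cdot(I-e_\delta(x))t\). We claim that at \(x\)
\begin{equation}\label{eq:proj}
  |\Pi_\delta-t\otimes t|^2+\delta^2|\nabla\Pi_\delta|^2\le Ca.
\end{equation}
We know that \(t\cdot Et\le Ca\) and \(|\nabla E|\le C/\delta\), while~\eqref{eq:cs} gives
\(|(\partial_jE)t|\le C\sqrt a/\delta\). If \(t\cdot Et\geq\lambda/8\), then~\eqref{eq:proj} holds because its left hand
side is bounded. Otherwise \(\lambda_1<\lambda/8\) and \(\lambda_2>7\lambda/8\). Near \(x\) we then have
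\(\Pi_\delta=q\otimes q\), where \(q\) is a smooth unit eigenvector for \(\lambda_1\). From
\(\lambda_2(1-(t\cdot q)^2)\le t\cdot Et\) we get \(|q-t|\le C\sqrt a\), for the proper sign of \(q\). Differentiating
\(Eq=\lambda_1q\) yields
\[|\partial_jq|\le\frac{|(\partial_jE)q|}{\lambda_2-\lambda_1}\le\frac{C\sqrt a}{\delta},\]
and~\eqref{eq:proj} follows.

Since \(\sigma[\gamma_+]\le\sigma_+\), integration of~\eqref{eq:proj} and Proposition~\ref{prop:second} give
\[
  \int_{\Cur}\int_c\mathbf{1}_W\big(\delta^{-2}|\Pi_\delta-t\otimes t|^2+|(\Pi_\delta\circ c)'|^2\big)\dd s\dd\gamma_+
  \le\frac{C}{\delta^2}\int_Wd_\delta\dd\mu\le C.
\]
By Fatou's lemma, the lower limit of the inner integral along \(\delta=1/j\) is \(\gamma_+\)-integrable. On each curve
where it is finite, a subsequence of \(\Pi_\delta\circ c\) converges to \(t\otimes t\) weakly in \(W^{1,2}\) on the part
inside \(W\). We conclude by the weak lower semicontinuity of the norm.
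\end{proof}

\section{Elimination of definite stresses}\label{sec:definite}

For \(n=3\), Theorem~\ref{thm:lines} gives the share \(\pi/4\) except where \(S\) is positive or negative definite.
In this section we show that such points can be avoided by a suitable choice of the minimizer. The idea is
to trade some hydrostatic tension in a ball for a stretched spherical membrane. The difficulty is that the set
where \(S\) is definite may have no interior, so the stress has to be rearranged first. We do this by duality
with monotone vector fields, which is familiar from the theory of cable webs~\cite{bmms}.

\subsection{A cut-off function adapted to a monotone field}

Recall that a field with \(e(v)\geq0\) on a ball is monotone there: \((v(y)-v(z))\cdot(y-z)\geq0\).
Such a field may grow arbitrarily fast, and the cut-off function below compensates for the growth. In this
section the constants \(c,C>0\) depend only on \(n\).

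\begin{proposition}\label{prop:cutoff}
There is \(c_1=c_1(n)>0\) with the following property. Let \(v\in C^1(\overline B_7;\Rn)\) satisfy \(e(v)\geq0\) and
\begin{equation}\label{eq:normal}
  1=\max_{\overline B_1}|v|\le\max_{\overline B_1}|v-R|,\qquad\text{for all rigid motions }R.
\end{equation}
Then there is \(0\le\psi\in C_c^\infty(B_7)\) such that \((1+|v|)(\psi+|\nabla\psi|)\le8\) and
\(\int\psi\Div v\dd x\geq c_1\).
\end{proposition}
\begin{proof}
Let \(m(x,s)=1+\max_{|y-x|\le s}|v(y)|\). We define
\[
  \psi(x)=\int_0^{6-|x|}\frac{\mathrm{d}s}{m(x,s)},\qquad|x|<6,
\]
and \(\psi=0\) elsewhere. Since \(m(x',s)\le m(x,s+|x-x'|)\), we have
\(\psi(x')\geq\psi(x)-|x-x'|/(1+|v(x)|)\). Thus \(\psi\) is Lipschitz, and \((1+|v|)(\psi+|\nabla\psi|)\le7\) a.e.
It suffices to show that \(J=\int\psi\Div v\dd x\geq c\), because a fine mollification of \(\psi\) then has all the
required properties.

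We first bound \(\psi\) from below along rays. Let \(|y|\le6\) and \(|p|\le1/2\). Monotonicity, applied to \(y\) and
\(p+v(y)/(2|v(y)|)\in\overline B_1\), gives
\begin{equation}\label{eq:cone}
  |v(y)|\le2v(y)\cdot(y-p)+14.
\end{equation}
For \(\theta\in\Sn\) and \(0\le r\le6\) put \(g_\theta(r)=2+v(r\theta)\cdot\theta\). Then
\(0\le g_\theta'(r)\le\Div v(r\theta)\) and \(1\le g_\theta(0)\le g_\theta(1)\le3\), and~\eqref{eq:cone} with \(p=0\) shows that
\begin{equation}\label{eq:radial}
  |v(r\theta)|\le Cg_\theta(r).
\end{equation}
Now let \(0\le r<r'\le6\), \(z=r'\theta\), and \(|y-r\theta|\le(r'-r)/12\). The point \(y\) lies on the segment from
\(p=r'(y-r\theta)/(r'-r)\) to \(z\), and \(|p|\le1/2\). As \(y-p\) is a non-negative multiple of \(z-y\), we have
\(v(y)\cdot(y-p)\le v(z)\cdot(y-p)\le7|v(z)|\). Together with~\eqref{eq:cone} and~\eqref{eq:radial} this gives
\(m(r\theta,(r'-r)/12)\le Cg_\theta(r')\), and consequently
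\(\psi(r\theta)\geq c\int_r^6\mathrm{d}r'/g_\theta(r')\). Using polar coordinates and Fubini's theorem we arrive at
\[
\begin{aligned}
  J&\geq c\int_{\Sn}\int_1^6g_\theta'(r)\int_r^6\frac{\mathrm{d}r'}{g_\theta(r')}\dd r\dd\theta
  =c\int_{\Sn}\int_1^6\bigg(1-\frac{g_\theta(1)}{g_\theta(r')}\bigg)\dd r'\dd\theta\\
  &\geq\frac c2\,\Hau^{n-1}(\{\,\theta\mid g_\theta(5)\geq6\,\}).
\end{aligned}
\]

If the last set contains a cap \(\{\,\theta\mid\theta\cdot\theta_0\geq4/5\,\}\), \(\theta_0\in\Sn\), we are done.
Otherwise, for each \(y\in\overline B_3\) there is \(\theta\) with \(g_\theta(5)<6\) and
\(\theta\cdot v(y)\geq\frac45|v(y)|\). Then, by~\eqref{eq:radial},
\[|v(y)|\le v(y)\cdot(5\theta-y)\le v(5\theta)\cdot(5\theta-y)\le C.\]
It follows that \(\psi\geq c\) on \(B_2\). Since \(|e(v)|\le\Div v\), Korn's inequality provides a rigid motion
\(R\) such that \(\tilde v=v-R\) satisfies \(\|\tilde v\|_{L^1(B_2)}\le CJ\). By~\eqref{eq:normal} there is
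\(y\in\overline B_1\) with \(|\tilde v(y)|\geq1\). The field \(\tilde v\) is monotone, so \(|\tilde v(z)|\geq1/2\) whenever
the angle between \(z-y\) and \(\tilde v(y)\) is at most \(\pi/3\). Hence \(\|\tilde v\|_{L^1(B_2)}\geq c\), and
\(J\geq c\) in this case as well.
\end{proof}

\subsection{Local replacement and generic minimizers}

We write \(\tau^{\rm ac}\) for the absolutely continuous part of a measure \(\tau\).

\begin{proposition}\label{prop:replace}
Let \(c_0=c_1/(16n)\), and let \(\sigma\) be feasible in~\eqref{eq:michell}. Assume that for a closed ball \(B\) of
radius \(7r\) and a constant matrix \(\bar S\geq\lambda I\), \(\lambda>0\), we have
\[
  r^{-n}|\sigma-\bar S\Leb^n|_1(B)+r^{1-n}|F|(B)\le c_0\lambda.
\]
Then there is a stress \(\tau\geq0\) on \(B\) such that \(\Div\tau=\Div(\sigma_+\mres B)\) in \(\Rn\), and
\[
  \tau(B)=\sigma_+(B),\qquad\tau^{\rm ac}(B)\le\sigma_+(B)-c_0\lambda r^nI.
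\]
\end{proposition}
\begin{proof}
After a translation and a scaling, \(B=\overline B_7\) and \(\lambda=1\). We claim that the functional
\[
  L(e(w))=\int_Be(w):\mathrm{d}\sigma_+-\frac{c_0}{|B_1|}\int_{B_1}\Div w\dd x,\qquad w\in C^1(B;\Rn),
\]
is non-negative when \(e(w)\geq0\). This is clear if \(w\) is rigid on \(B_1\). Otherwise we subtract the best
uniform approximation of \(w\) on \(\overline B_1\) by a rigid motion, and normalize, to get a field \(v\)
satisfying~\eqref{eq:normal}. Let \(\psi\) be given by Proposition~\ref{prop:cutoff}. We test~\eqref{eq:equil}
with \(\psi v\) and use \(\int\bar S:\nabla(\psi v)\dd x=0\):
\[
\begin{aligned}
  8\int_Be(v):\mathrm{d}\sigma_+&\geq\int\psi\,e(v):\mathrm{d}\sigma\\
  &=\int\psi\,\bar S:e(v)\dd x+\ell(\psi v)-\int v\otimes\nabla\psi:\mathrm{d}(\sigma-\bar S\Leb^n)
  \geq c_1-8c_0\geq\frac{c_1}{2}.
\end{aligned}
\]
Since \(\int_{B_1}\Div v\dd x\le|\Sn|=n|B_1|\), the claim follows.

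The domain of \(L\) is a subspace of \(C(B;\Sym_n)\) containing the order unit \(I\). By the extension theorem of
M.~Riesz, \(L\) extends to a positive functional on \(C(B;\Sym_n)\), that is, to a stress \(\tau_0\geq0\) on \(B\). Put
\[
  \tau=\tau_0+\frac{c_0}{(n-1)|B_1|}\,(I-x\otimes x)\,\Hau^{n-1}\mres\Sn.
\]
The divergence theorem on the sphere and in the ball gives
\[\int_{\Sn}(I-x\otimes x):e(w)\dd\Hau^{n-1}=(n-1)\int_{B_1}\Div w\dd x.\]
Therefore \(\int e(w):\mathrm{d}\tau=\int_Be(w):\mathrm{d}\sigma_+\) for all \(w\). Linear fields \(w\) show that
\(\tau(B)=\sigma_+(B)\) and \(\tau_0(B)=\sigma_+(B)-c_0I\). Finally, \(\tau^{\rm ac}\le\tau_0\).
\end{proof}

We combine this replacement with a Baire category argument of the kind used for differential
inclusions~\cite{kirchheim}. We also need a theorem of De Philippis and Rindler~\cite[Corollary~1.13]{dpr}:
if \(\Div\sigma\) is a measure, then \(\det S=0\) almost everywhere with respect to the singular part of \(\mu\).

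\begin{theorem}\label{thm:rank}
For every load \(F\), the stresses \(\sigma\in\Sigma(F)\) with \(\rank S_\pm\le n-1\), \(\mu\)-a.e., form a residual,
and in particular non-empty, subset of \(\Sigma(F)\).
\end{theorem}
\begin{proof}
For a stress \(\tau\geq0\) let
\[
  j(\tau)=\int\lambda_{\min}\bigg(\frac{\mathrm{d}\tau}{\mathrm{d}|\tau|_1}\bigg)\dd|\tau|_1
  =\inf\bigg\{\int\Xi:\mathrm{d}\tau\ \bigg|\ \Xi\in C(\Rn;\Sym_n),\ \Xi\geq0,\ \tr\Xi=1\bigg\},
\]
where the second equality follows from Lusin's theorem. The functional \(j\) is additive on mutually
singular measures, and \(j(\tau)\le\lambda_{\min}(\tau(\Rn))\). By the theorem just quoted,
\(j(\sigma_+)=j(\sigma_+^{\rm ac})\) for all \(\sigma\in\Sigma(F)\).

According to Proposition~\ref{prop:set}, the function \(\sigma\mapsto j(\sigma_+)\) is upper semicontinuous on
the compact metric space \(\Sigma(F)\). Its points of continuity therefore form a residual set. We will show that
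\(j(\sigma_+)=0\) at each of them. The same argument for the load \(-F\) takes care of \(\sigma_-\).

Suppose that \(j(\sigma_+)>0\), and let \(\bar S(x)\) be the density of \(\sigma^{\rm ac}\). For some \(\lambda>0\) the
set \(W=\{\bar S\geq\lambda I\}\) has positive, and finite, Lebesgue measure. Let \(0<\eps<c_0\lambda/6\). By the
differentiation theorem for measures and Vitali's covering theorem, there are finitely many disjoint closed
balls \(B^i\), with centres \(x_i\in W\) and radii \(7r_i<\eps\), such that \(\sum_ir_i^n\geq c|W|\) and
\begin{equation}\label{eq:vitali}
  r_i^{-n}|\sigma-\bar S_i\Leb^n|_1(B^i)+r_i^{1-n}|F|(B^i)\le\eps,\qquad\bar S_i=\bar S(x_i).
\end{equation}
In each \(B^i\) we replace \(\sigma_+\) with the stress \(\tau_i\) of Proposition~\ref{prop:replace}, and we keep
\(\sigma_-\). This changes neither the divergence nor the total trace. By Proposition~\ref{prop:set}, the result
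is a stress \(\sigma^\eps\in\Sigma(F)\) whose tensile part equals \(\tau_i\) on \(B^i\), and \(\sigma_+\) outside of the
balls. Since \(\tau_i(B^i)=\sigma_+(B^i)\), we have \(\sigma^\eps\to\sigma\) weakly\(^*\) as \(\eps\searrow0\).

As \(\bar S_i\geq0\), the bound~\eqref{eq:vitali} implies that \(\tr\sigma_-(B^i)\le\eps r_i^n\). It also gives
\[
\begin{aligned}
  j(\sigma_+\mres B^i)&\geq\lambda_{\min}(\bar S_i)|B^i|-\eps r_i^n,\\
  j(\tau_i^{\rm ac})&\le\lambda_{\min}(\sigma_+(B^i))-c_0\lambda r_i^n
  \le\lambda_{\min}(\bar S_i)|B^i|+(2\eps-c_0\lambda)r_i^n.
\end{aligned}
\]
Summing over \(i\), we get \(j(\sigma^\eps_+)\le j(\sigma_+)-\frac12c\,c_0\lambda|W|\) for all small \(\eps\).
Hence \(\sigma\) is not a point of continuity.
\end{proof}

\section{The obstruction created by biaxial tension}\label{sec:cost}

We now show that the loss in Theorem~\ref{thm:lines} is real. First we build a tensile stress in \(\R^k\) which
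contains few curves. Then we place copies of it on slightly curved sheets in \(\Rn\), in such a way that the load
is smooth and leaves no room for a rearrangement. The case needed for~\eqref{eq:main} is \(k=2\), \(n=3\).

\subsection{A tensile stress with dense cuts}

We start from the hydrostatic stress \(I\), whose trace is \(k\), and insert thin layers with normals \(b\), in
which the stress is close to \(b\otimes b\) and has trace close to one. Such a layer transmits the same force, but it
lets through only about one unit of curves per unit of area. Layers in all directions and at all scales then
limit the total length of the curves. The way we test the curves with a sequence of densities is modelled
on Martio's approximation modulus~\cite{martio}.

Let \(k\geq2\), \(0<\eps<1/2\), and \(Q=(0,1)^k\). We fix \(0\le\zeta\in C_c^\infty(\R^k)\) with \(\zeta=1\) on \(Q\) and
\(\int\zeta\le1+\eps\).

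\begin{proposition}\label{prop:flat}
For each compact set \(A_0\subset Q\) with \(|A_0|>1-\eps\) there is a bounded, compactly supported Borel field
\(T:\R^k\to\Sym_k\), \(T\geq0\), with the following properties.
\begin{enumerate}
\item \(\Div T=\nabla\zeta\), \(\int\tr T=k\int\zeta\), and \(T\) is smooth in \(\R^k\setminus A_0\).
\item Each family \(\gamma\) of curves in \(\R^k\) with \(\tr\sigma[\gamma]\le(\tr T)\Leb^k\) satisfies
\(V(\gamma)\le k\vartheta_k+C\eps\), where \(C\) depends only on \(k\).
\end{enumerate}
\end{proposition}
\begin{proof}
Let \((b_j)\) be a dense sequence in \(\mathbb{S}^{k-1}\). Choose \(P\in C_c^\infty(-2,2)\) with \(P''\geq-1\)
everywhere and \(P''=-1\) on \([-1,1]\). Such a profile is obtained by integrating twice a suitable even function
with zero mean.

We define by induction smooth fields \(T_j\), supported in pairwise disjoint compact sets \(Z_j\subset Q\), and
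compact sets \(A_j\subset A_{j-1}\setminus Z_j\) with \(|A_j|>1-\eps\). At step \(j\) we take
\(\xi_j,\chi_j\in C_c^\infty(Q\setminus\bigcup_{i<j}Z_i;[0,1])\), supported within the distance \(1/j\) from
\(A_{j-1}\), such that \(\xi_j=1\) on \(A_{j-1}\) and \(\chi_j=1\) near \(\spt\xi_j\). We then choose a period \(l_j>0\) with
\begin{equation}\label{eq:period}
  l_j(1+\|\nabla\xi_j\|_{L^\infty})\le1/j,
\end{equation}
and write \(D_j(x)=\dist(b_j\cdot x,l_j\mathbb{Z})\). For a width \(0<w_j<l_j/6\) we put
\[
\begin{gathered}
  p_j(s)=\sum_{i\in\mathbb{Z}}w_j^2P\Big(\frac{s-il_j}{w_j}\Big),\qquad
  \varphi_j(x)=(1-\eps)\chi_j(x)p_j(b_j\cdot x),\qquad
  T_j=(\Delta\varphi_j)I-\nabla^2\varphi_j,\\
  Z_j=\spt\chi_j\cap\{D_j\le2w_j\},\qquad A_j=A_{j-1}\cap\{D_j\geq3w_j\}.
\end{gathered}
\]
The field \(T_j\) is divergence free and has zero mean. As \(w_j\searrow0\), we have \(|A_j|\to|A_{j-1}|\) and, uniformly,
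\[
  T_j=(1-\eps)\chi_j\,p_j''(b_j\cdot x)(I-b_j\otimes b_j)+O(w_j),
\]
with no error term on \(\spt\xi_j\). We fix \(w_j\) so small that \(|A_j|>1-\eps\) and
\(-I\le T_j\le(1+\max P'')I\). This completes the induction.

Let \(T=\zeta I+\sum_jT_j\) and \(A=\bigcap_jA_j\). The terms of the series have disjoint supports in \(Q\), so \(T\) is
bounded and non-negative, and the series converges in \(L^1\). It is locally finite outside of \(A_0\). This proves
point~1. Moreover, \(T=I\) on \(A\) and \(|A|\geq1-\eps\), whence
\begin{equation}\label{eq:offA}
  \int_{\R^k\setminus A}\tr T\dd x\le2k\eps.
\end{equation}

To prove point~2, let \(f_j\) be the piecewise affine function with \(f_j(0)=0\) whose slope is \(l_j/(2w_j)\) within
the distance \(w_j\) from \(l_j\mathbb{Z}\), and zero elsewhere. Then \(|f_j(s)-s|\le l_j\). We define
\[
  g_j(x)=\xi_j(x)f_j'(b_j\cdot x)=\frac{l_j}{2w_j}\,\xi_j(x)\mathbf{1}_{\{D_j\le w_j\}}(x).
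\]
Where \(g_j>0\) we have \(T=I-(1-\eps)(I-b_j\otimes b_j)\), and thus \(\tr T=1+(k-1)\eps\). Integration by parts in the
direction \(b_j\) and~\eqref{eq:period} give \(\int g_j\le\int\xi_j+1/j\le1+1/j\). Therefore
\begin{equation}\label{eq:budget}
  \limsup_{j\to\infty}\int_{\Cur}\int_cg_j\dd s\dd\gamma\le\limsup_{j\to\infty}\int g_j\tr T\dd x\le1+(k-1)\eps.
\end{equation}

Now fix \(b\in\mathbb{S}^{k-1}\) and a subsequence along which \(b_j\to b\). Let \(c\) be any curve, and let
\(\theta\in C^1_c(0,1)\), \(|\theta|\le1\). Integrating by parts, and using~\eqref{eq:period} and
\(\mathbf{1}_A\le\xi_j\le1\), we find that
\[
\begin{aligned}
  \int_cg_j\dd s&\geq\int_0^1\theta\,\xi_j(c)\,[f_j(b_j\cdot c)]'
  =\int_0^1\theta\,\xi_j(c)\,b_j\cdot c'+O(1/j)\\
  &\geq\int_0^1\mathbf{1}_A(c)|b\cdot c'|-\int_0^1(|b\cdot c'|-\theta\,b\cdot c')-o(1).
\end{aligned}
\]
We let \(j\to\infty\) along the subsequence, and then let \(\theta\) approach the sign of \(b\cdot c'\). This gives
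\(\liminf_j\int_cg_j\dd s\geq\int_c\mathbf{1}_A|b\cdot t|\dd s\). Fatou's lemma and~\eqref{eq:budget} now imply that
\[
  \int_{\Cur}\int_c\mathbf{1}_A|b\cdot t|\dd s\dd\gamma\le1+(k-1)\eps,\qquad\forall b\in\mathbb{S}^{k-1}.
\]
Averaging over \(b\) we get \(K_k\tr\sigma[\gamma](A)\le1+(k-1)\eps\). In view of~\eqref{eq:theta}
and~\eqref{eq:offA}, the proof is complete.
\end{proof}

\subsection{Curved sheets with a smooth load}

Let \(n=k+m\) with \(m\geq1\), and let \(a_1,\dots,a_m\in\mathbb{S}^{k-1}\) be vectors to be specified later. We take a
dense open set \(O\subset\R\) of so small measure that the set
\(\{\,x\in Q\mid a_\alpha\cdot x\notin O\text{ for all }\alpha\,\}\) contains a compact set \(A_0\) with
\(|A_0|>1-\eps\). Let \(T\) be the corresponding field from Proposition~\ref{prop:flat}.

The sheets will be curved over \(O\), and flat to a very high order where \(T\) is rough. Choose functions
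\(0\le\beta_i\in C_c^\infty(O)\), \(i=1,2,\dots\), whose positivity sets cover \(O\). Each field
\(\beta_i(a_\alpha\cdot x)T(x)\) is smooth and compactly supported. We define \(h\) by \(h(0)=h'(0)=0\) and
\(h''=\sum_i\eps_i\beta_i\). If the numbers \(\eps_i>0\) decrease fast enough, then
\begin{equation}\label{eq:h}
  h\in C^\infty(\R),\qquad h''>0\text{ on }O,\qquad m\,(h')^2\le\eps,\qquad
  h''(a_\alpha\cdot x)T(x)\in C_c^\infty(\R^k;\Sym_k).
\end{equation}
For \((x,y)\in\R^k\times\R^m\) we put
\[
  H(x)=(h(a_\alpha\cdot x))_{\alpha=1}^m,\qquad\Psi(x,y)=(x,y+H(x)),\qquad
  G(x)=\begin{pmatrix}I\\ \nabla H(x)\end{pmatrix}\in\R^{n\times k}.
\]
The map \(\Psi\) is a volume preserving diffeomorphism. The range of \(G\) is the tangent space to the sheets
\(\Psi(\R^k\times\{y\})\), and \(I\le G^TG\le(1+\eps)I\). Each \(\tau\in\mathcal{M}(\Rn;\Sym_k)\) defines a stress
\(\hat\tau=\Psi_\#(G\tau G^T)\) tangent to the sheets. For \(w\in C_c^\infty(\Rn;\Rn)\) and \(\tilde w=w\circ\Psi\), the
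chain rule gives
\begin{equation}\label{eq:lift}
\begin{aligned}
  \int e(w):\mathrm{d}\hat\tau&=\int G^T\nabla_x\tilde w:\mathrm{d}\tau\\
  &=\int\nabla_x(G^T\tilde w):\mathrm{d}\tau
  -\sum_{\alpha=1}^m\int\tilde w_{k+\alpha}\,h''(a_\alpha\cdot x)\dd(a_\alpha\cdot\tau a_\alpha).
\end{aligned}
\end{equation}
Liftings of this type, and test fields similar to the one in the next proof, appear in the theory of optimal
vaults and membranes~\cite{vault,membrane}.

Finally, we take a probability density \(\omega\in C_c^\infty(\R^m)\), and define
\[\tau_0=\omega(y)T(x)\Leb^n,\qquad F=-\Div\hat\tau_0.\]

\begin{proposition}\label{prop:rigid}
The following statements hold for this choice of \(F\).
\begin{enumerate}
\item \(F\) is a load of class \(C_c^\infty\), \(\hat\tau_0\in\Sigma(F)\), and \(p^*(F)\geq k\).
\item Each \(\sigma\in\Sigma(F)\) equals \(\hat\tau\) for some \(\tau\geq0\) such that \(\Div_x(\tau-\tau_0)=0\) and
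\(a_\alpha\cdot(\tau-\tau_0)a_\alpha=0\), \(\alpha=1,\dots,m\).
\end{enumerate}
\end{proposition}
\begin{proof}
\begin{enumerate}
\item Let \(\mathbf{e}_i\) denote the coordinate vectors. By~\eqref{eq:lift},
\[
  F\circ\Psi=-\omega(y)\Big[G\nabla\zeta+\sum_\alpha h''(a_\alpha\cdot x)\,(a_\alpha\cdot Ta_\alpha)\,\mathbf{e}_{k+\alpha}\Big],
\]
which is smooth and compactly supported owing to~\eqref{eq:h}. The work of \(F\) on rigid motions vanishes, because
\(\hat\tau_0\) is symmetric. By Proposition~\ref{prop:duality} we may test~\eqref{eq:equil} with the identity map.
For each feasible \(\sigma\) this gives
\[
  |\sigma|_1(\Rn)\geq\tr\sigma(\Rn)=\tr\hat\tau_0(\Rn)=|\hat\tau_0|_1(\Rn)\geq\int\tr T\dd x\geq k.
\]
Hence \(\hat\tau_0\) is optimal, and all optimal stresses are non-negative.

\item Consider the field
\[
  v(x,y)=\bigg(\sum_\alpha a_\alpha\int_0^{a_\alpha\cdot x}h'(s)^2\dd s,\ y-2H(x)\bigg).
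\]
Its gradient is bounded, and for \(z=(z',z'')\in\R^k\times\R^m\) we have
\begin{equation}\label{eq:calib}
  z\cdot e(v)z=|z''-\nabla H\,z'|^2.
\end{equation}
Thus \(e(v)\geq0\), and its kernel is the range of \(G\). For \(\sigma\in\Sigma(F)\) we have \(\sigma\geq0\) and
\(\int e(v):\mathrm{d}\sigma=\ell(v)=\int e(v):\mathrm{d}\hat\tau_0=0\). So the range of \(S\) lies in that of \(G\), which
means that \(\sigma=\hat\tau\) with \(\tau\geq0\).

Let \(\varrho=\tau-\tau_0\). In~\eqref{eq:lift}, the test functions \(G^T\tilde w\) and \(\tilde w_{k+\alpha}\) can be
prescribed independently. Therefore \(\Div\hat\varrho=0\) implies that \(\Div_x\varrho=0\), and that
\(a_\alpha\cdot\varrho a_\alpha\) vanishes on \(\{a_\alpha\cdot x\in O\}\). To remove the last restriction, we fix
\(a=a_\alpha\) and write \(x=sa+x'\) with \(x'\perp a\). Given a test function \(\theta(x',y)\), we define a finite measure
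\(\nu\) on \(\R\) by \(\int f\dd\nu=\int f(s)\theta\dd(a\cdot\varrho a)\). Testing \(\Div_x\varrho=0\) with \(f(s)\theta a\) gives
\[
  \int f'\dd\nu=-\int f(s)\nabla_{x'}\theta\cdot\mathrm{d}(\varrho a),\qquad\forall f\in C_c^\infty(\R).
\]
Hence \(\nu\) is a function of bounded variation. Its right continuous representative vanishes on the dense open
set \(O\), and therefore everywhere. As \(\theta\) is arbitrary, \(a\cdot\varrho a=0\).\qedhere
\end{enumerate}
\end{proof}

\begin{theorem}\label{thm:example}
Let \(k\geq2\), and assume that \(n\geq k(k+1)/2\) or \(n\geq2k\). For each \(\eps>0\) there is a non-zero load
\(F\in C_c^\infty(\Rn;\Rn)\) such that every \(\sigma\in\Sigma(F)\) is non-negative, has rank at most \(k\), and satisfies
\[
  \Lambda(\sigma)\le(\vartheta_k+\eps)\,p^*(F).
\]
When \(n\geq k(k+1)/2\), the load can be chosen so that the optimal stress is unique, and is a bounded function with
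compact support.
\end{theorem}
\begin{proof}
We use the construction above. Let \(\sigma=\hat\tau\in\Sigma(F)\) and \(\varrho=\tau-\tau_0\).

If \(n\geq k(k+1)/2\), then \(m\geq\dim\Sym_{k-1}\). We choose \(a_\alpha\in\R^{k-1}\times\{0\}\) so that the matrices
\(a_\alpha\otimes a_\alpha\) span \(\Sym_{k-1}\). Proposition~\ref{prop:rigid} gives \(\varrho_{ij}=0\) for \(i,j<k\), and then
\(\partial_k\varrho_{ik}=0\) for \(i<k\). A finite measure which is invariant under translations in one direction is
zero, so \(\varrho_{ik}=0\) for \(i<k\). The last row of \(\Div_x\varrho=0\) now gives \(\varrho_{kk}=0\) in the same way.
Thus \(\Sigma(F)=\{\hat\tau_0\}\). If instead \(n\geq2k\), we include \(\mathbf{e}_1,\dots,\mathbf{e}_k\) among the vectors
\(a_\alpha\), so that the diagonal of \(\varrho\) vanishes. In both cases \(\tr\tau=\tr\tau_0\).

Since \(\sigma_-=0\), only families with \(\sigma[\gamma]\le\sigma\) contribute to \(\Lambda(\sigma)\). For such a family
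\(\int e(v):\mathrm{d}\sigma[\gamma]=0\), so by~\eqref{eq:calib} almost every curve is tangent to the sheets. The
projection \(\Pi(x,y)=x\) therefore shortens the curves at most by the factor \((1+\eps)^{1/2}\). The family \(\gamma'\) of
projected curves satisfies
\[
  \tr\sigma[\gamma']\le\Pi_\#\tr\sigma\le(1+\eps)\,\Pi_\#\tr\tau=(1+\eps)(\tr T)\Leb^k.
\]
Applying Proposition~\ref{prop:flat} to \(\gamma'/(1+\eps)\), and recalling that \(p^*(F)\geq k\), we obtain
\[
  V(\gamma)\le(1+\eps)^{3/2}(k\vartheta_k+C\eps)\le(\vartheta_k+C'\eps)\,p^*(F).
\]
As \(C'\) depends only on \(k\), it remains to rename \(\eps\).
\end{proof}

\subsection{The sharp share of curves}

We can now collect the results.

\begin{theorem}\label{thm:main}
The following statements hold.
\begin{enumerate}
\item For every regular load \(F\) in \(\Rn\), \(n\ge2\), and every \(\sigma\) in a residual subset of \(\Sigma(F)\), there are
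families \(\gamma_\pm\) of injective curves with \(\sigma[\gamma_\pm]\le\sigma_\pm\) and
\(V(\gamma_+)+V(\gamma_-)\geq\vartheta_{n-1}\,p^*(F)\).
\item For every \(n\geq3\) and \(0<\eps<1-\pi/4\) there is a non-zero load \(F\in C_c^\infty(\Rn;\Rn)\) whose optimal stress
\(\sigma\) is unique and satisfies \(\Lambda(\sigma)\le(\pi/4+\eps)p^*(F)\). No superposition of rectifiable curves carries this
load with the volume \(p^*(F)\), so the problem~\eqref{eq:curves} has no solution.
\item We have \(\Theta_3=\pi/4\), and \(\vartheta_{n-1}\le\Theta_n\le\vartheta_{\lfloor n/2\rfloor}\) for \(n\geq4\).
\end{enumerate}
\end{theorem}
\begin{proof}
\begin{enumerate}
\item A feasible stress has no atoms. Indeed, testing~\eqref{eq:equil} with \(rw((x-x_0)/r)\) and letting \(r\searrow0\)
gives \(e(w)(0):\sigma(\{x_0\})=0\) for all \(w\in C^1_c\). We may therefore apply Theorem~\ref{thm:lines} with a set \(U\) of
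full \(\mu\)-measure, and with \(k=n-1\), to the stresses provided by Theorem~\ref{thm:rank}.
\item This is Theorem~\ref{thm:example} with \(k=2\), combined with Remark~\ref{rem:attain}.
\item The lower bounds follow from point~1. The upper bounds follow from point~2 for \(n=3\), and from
Theorem~\ref{thm:example} with \(k=\lfloor n/2\rfloor\) for \(n\geq4\).\qedhere
\end{enumerate}
\end{proof}

Let us finish by commenting on the scope of these results. The restriction \(n\geq3\) in point~2 is necessary, as
point~1 shows, since \(\vartheta_1=1\). The stress in point~2 has compact support, so it remains the unique minimizer in
every design domain which contains this support. For loads that are not regular, Section~\ref{sec:regularity} still
describes the structure in the open set where the load has locally bounded variation, but we make no claim about
the rest. Our extremal loads are distributed, and we do not know whether~\eqref{eq:curves} always has a solution for
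finitely many point forces in \(\R^3\). By Theorems~\ref{thm:lines} and~\ref{thm:rank}, biaxial tension or compression is
the only possible obstruction in that case.

\end{document}
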